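# Failure of the local limit theorem for non-symmetric walks on hyperbolic groups, and of the strong ratio limit property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finitely supported random walks on a hyperbolic group whose return probabilities are $O(R^{-n}n^{-p})$, where $1/R$ is the spectral radius and $p$ is arbitrarily large. For these walks Ancona's inequality fails at $R$, and the $R$-Martin compactification is not the Gromov compactification. So symmetry cannot be removed from Gouëzel's theorems. We also show that the ratios $\mu^{*n}(x)/\mu^{*n}(e)$ need not converge. This happens for a finitely supported walk on a hyperbolic group, and for a symmetric finitely supported walk on a free product of two amenable groups.

## 1. Introduction

Let $\mu$ be a finitely supported probability measure on a group. It is *admissible* if its support generates the group as a semigroup, and *aperiodic* if $\mu^{*n}(e)>0$ for all large $n$. Let $R$ be the radius of convergence of the Green function $G_r(x,y)=\sum_n r^n\mu^{*n}(x^{-1}y)$. We answer two questions about the asymptotics of $\mu^{*n}$.

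**Is symmetry needed on hyperbolic groups?** For admissible $\mu$ on a non-elementary hyperbolic group and $r<R$, Ancona [An] proved that
$$G_r(x,z)\le C\,G_r(x,y)\,G_r(y,z)\qquad\text{for $y$ on a geodesic }[x,z],$$
and deduced that the $r$-Martin compactification is the Gromov compactification. For *symmetric* $\mu$, Gouëzel [G1], completing a strategy of Gouëzel and Lalley [GL], extended both facts to $r=R$. In the aperiodic case he obtained the local limit theorem
$$\mu^{*n}(x)\sim C(x)R^{-n}n^{-3/2}.$$

Without symmetry, this asymptotic holds on free groups (Lalley [La]), and Ancona's inequality at $R$ holds on cocompact Fuchsian groups [G1, Appendix A]. About the general case, Gouëzel writes [G1, §1]: "We expect that the first step (Ancona inequalities) should be true without any symmetry assumption on the measure." Different behaviour was known for measures with infinite support [G2], and for groups with abelian parabolic subgroups of high rank [Ca, DPT].

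**Theorem A.** *There is a torsion-free non-elementary hyperbolic group $\Gamma$ which carries, for every $p$, a finitely supported admissible aperiodic probability measure $\mu$ with the following properties.*

1. *$\sum_n n^pR^n\mu^{*n}(e)<\infty$.*
2. *For each $k\ge1$ there are $b_k\in\Gamma$ of length $2k+1$ and $\tau_k$ on a geodesic $[e,b_k]$ such that*
$$G_R(e,b_k)\ge 2^k\,G_R(e,\tau_k)\,G_R(\tau_k,b_k).$$
3. *The Martin kernels $y\mapsto G_R(x,y)/G_R(e,y)$ do not all extend continuously to the Gromov compactification.*

**Do ratio limits always exist?** An admissible aperiodic $\mu$ has the *strong ratio limit property* (SRLP) if $\mu^{*n}(x)/\mu^{*n}(e)$ converges for every $x$. This is the basic hypothesis in the theory of ratio-limit boundaries and of the associated Toeplitz algebras [DO, W2, DDG].

SRLP holds on amenable groups [Av, DS]. It also follows from local limit theorems, so it holds for symmetric walks on hyperbolic groups [G1] and for large classes of symmetric walks on relatively hyperbolic groups [Du, DPT]. Whether it always holds is recorded as open by Dor-On, Dussaule and Gekhtman [DDG], and again in 2026 in [DGP]. Counterexamples were known on non-transitive graphs [Ko] and on manifolds [Li].

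**Theorem B.** *The hyperbolic group $\Gamma*\Gamma$ carries a finitely supported admissible aperiodic probability measure without SRLP.*

**Theorem C.** *There are $3$-generated amenable groups $\Sigma_1,\Sigma_2$ such that the relatively hyperbolic group $\Sigma_1*\Sigma_2$ carries a symmetric finitely supported admissible aperiodic probability measure without SRLP.*

Thus symmetry and hyperbolicity together imply SRLP, but neither does alone. The group $\Gamma$ has a concrete small cancellation presentation. The measures, and the groups $\Sigma_i$, come from fixed point and Baire category arguments.

**Outline.** The relations of $\Gamma$ compress certain positive words of length $100^k$ to length $2k+1$. These words are indexed by sequences of $k$ signs, and they run along horocycles. We choose a walk with a strong drift along positive letters. We tune it so that the words indexed by prefixes of one aperiodic sequence $\omega$ have weight of order $1$, while all deviations from $\omega$ are heavily penalized. Since $\omega$ has no long repetitions, moving between parallel favoured horocycles is expensive. They then play the role of the spectrally degenerate parabolic cosets in [DDG].

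Sections 2 and 3 give a hierarchical decomposition of all words. Section 4 sums over it and tunes the weights. Sections 5 and 6 prove the theorems. Aperiodic optimal sequences appear in a different setting in [BM], and the scale-by-scale treatment of defects is in the spirit of [FS].

## 2. The group

Put $\lambda=100$ and $A=\{\pm1\}\times\mathbb Z/N_0$. The first coordinate $\chi(a)$ of $a\in A$ is its *colour*. A *positive word* is a word over $A$. A *dimer* is a positive word $ab$ with $\chi(a)=1$ and $\chi(b)=-1$.

For $i=\pm1$ and $a\in A$, choose positive words $\phi_i(a)$ of length $\lambda$ such that:

- **(S1)** $\phi_i(a)$ begins and ends with $a$, and $\phi_i$ commutes with the translations of $\mathbb Z/N_0$.
- **(S2)** No two-letter word occurs twice in the family $\{\phi_i(a)\}_{i,a}$.
- **(S3)** The colours in $\phi_i(a)$ sum to $4\chi(a)+2i$, and $\phi_i(a)$ contains $4-3i\chi(a)$ dimers.

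To do this, first choose a colour sequence for each of the four pairs $(i,\chi(a))$. It needs between 47 and 53 letters of each colour, with the colour $-\chi(a)$ arranged in 1 or 7 interior intervals. Next choose the $4\cdot99$ successive differences of second coordinates to be distinct integers, summing to zero in each of the four words. Finally take $N_0$ large.

Let $F$ be the free group on $A$. By (S1), $\phi_i$ extends to an endomorphism of $F$ that sends reduced words to reduced words. So
$$\Gamma=\langle A,t_+,t_-\mid t_i\,a\,t_i^{-1}=\phi_i(a)\rangle$$
is a multiple HNN extension of $F$.

By (S1) and (S2), no two-letter word occurs twice in the cyclic relators and their inverses. The relators have length 103, so the presentation is $C'(1/6)$. Hence $\Gamma$ is torsion-free and hyperbolic, and a trivial word of length $n$ bounds a van Kampen diagram with at most $n$ faces [LS, BH]. It is non-elementary because it contains $F$.

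**Notation.** A word $W$ has length $|W|$ and value $\overline W\in\Gamma$, and we also view it as a path in the Cayley graph. We write $|g|_\Gamma$ for word length in $\Gamma$ and $|f|$ for reduced length in $F$. A positive word $w$ has *positions* $0,\dots,|w|$, and $w[x,y]$ is its subword between two positions. Subwords are always contiguous. The generators $a^{-1}$ and $t_i^{\pm1}$ are called *rare*. The constant $C$ may change from line to line. In Sections 2 and 3 it depends only on $\Gamma$.

Let $\pi:\Gamma\to F(t_+,t_-)$ be the homomorphism killing $A$. Let the *height* $h:\Gamma\to\mathbb Z$ be the homomorphism with $h(t_i)=1$ and $h(a)=0$. Sending $a$ to translation by $1$ and $t_i$ to dilation by $\lambda$ gives an affine action on $\mathbb R$. Its translation part $X$ satisfies
$$X(gg')=X(g)+\lambda^{h(g)}X(g'),\qquad X(a)=1,\qquad X(t_i)=0.$$

A *type* is a finite sign sequence $v=v_1\cdots v_d$. Put $t_v=t_{v_1}\cdots t_{v_d}$ and $\phi_v=\phi_{v_1}\circ\dots\circ\phi_{v_d}$, so that $t_vft_v^{-1}=\phi_v(f)$ for $f\in F$. The word $\phi_v(a)$ is a *block* of type $v$ and *level* $d$.

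**Lemma 2.1.** *Let $u$ be positive. If three consecutive letters of $\phi_j(a)$ occur in $\phi_i(u)$, then $j=i$, and they occupy the same place in the image of a letter $a$ of $u$. Every occurrence of $\phi_{v'}(a)$ in $\phi_v(u)$ with $|v'|\le|v|$ is aligned: $v'$ is a prefix of $v$, and the occurrence starts at a multiple of $\lambda^{|v'|}$.*

*Proof.* Two consecutive letters among the three lie in the image of one letter of $u$, so (S2) gives the first claim. The second follows by induction on $|v'|$. ∎

For $0\le r\le\infty$, let $Q_r(w)$ be the least number of factors needed to write the positive word $w$ as a product of subwords of blocks whose types have at most $r$ minus signs. Put $Q=Q_\infty$.

**Lemma 2.2.** *Let $g=w_0\xi_1w_1\cdots\xi_Vw_V$ in $\Gamma$, with $w_i$ positive and $\xi_i$ rare.*

1. *If $g=\phi_v(f)$ with $f\in F$, then $\sum Q(w_i)\le7V+|f|$.*
2. *In general, $\sum Q(w_i)\le7(V+|g|_\Gamma)$.*
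3. *If $g=e$ and at most $r$ of the $\xi_i$ equal $t_-^{\pm1}$, then $\sum Q_r(w_i)\le7V$.*

*Proof.* The function $Q_r$ is monotone under taking subwords, and
$$Q_r(w)+Q_r(w')-1\le Q_r(ww')\le Q_r(w)+Q_r(w').$$
We claim that
$$Q_r\circ\phi_+=Q_r,\qquad Q_{r+1}\circ\phi_-=Q_r.\tag{1}$$
The inequalities $\le$ are clear. Conversely, take a factorization of $\phi_i(w)$, and assign each letter of $w$ to the factor containing the 50th letter of its image. Suppose a factor receives a subword $u$ with $|u|\ge2$. It then contains at least three consecutive letters of the image of each letter of $u$. By Lemma 2.1, the block containing this factor is of the form $\phi_i(\phi_{v'}(a))$, with $u$ a subword of $\phi_{v'}(a)$. Single letters are themselves blocks, so (1) follows.

We now extend $Q_r$ to a quasimorphism of $F$, as in Brooks's construction [Br]. For a reduced word, add $Q_r$ over its maximal positive subwords and subtract the corresponding sum for its inverse. This is additive up to $1$ on reduced products, hence up to $3$ on all products, and (1) still holds.

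For part 1, apply Britton's lemma. The word can be reduced to $g\in F$ by multiplying adjacent elements of $F$ and by the moves $t_ift_i^{-1}\to\phi_i(f)$ and $t_i^{-1}\phi_i(f)t_i\to f$. Track the sum of $Q$ over the elements of $F$ present. Initially it is at least $\sum Q(w_i)-V$. The moves preserve it, and each of the at most $2V$ multiplications changes it by at most $3$. It ends at $Q(g)=Q(f)\le|f|$.

Part 2 follows by appending a geodesic word for $g^{-1}$.

For part 3, let $h_-$ be the exponent sum of $t_-$ along the word. Repeat the argument, evaluating each element of $F$ with $Q_j$, where $j=\max h_--h_-\in[0,r]$. By (1) the moves again preserve the sum, and $Q_j\ge Q_r$ on positive words. ∎

**The favoured sequence.** Given any sign sequence $\theta=(\theta_n)_{n\ge1}$, let $\omega=\omega_1\omega_2\cdots$ be the concatenation of the words
$$\underbrace{\theta_n\cdots\theta_n}_{n+1}\,(-\theta_n)\,\underbrace{\theta_n\cdots\theta_n}_{n+1},\qquad n=1,2,\dots$$
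The symbols that differ from both neighbours are exactly the middle ones, and their successive distances are $6,8,10,\dots$. So a subword containing two consecutive such symbols, together with their neighbours, occurs only once. Therefore
$$\omega_{d+1}\cdots\omega_{d+r}=\omega_{d'+1}\cdots\omega_{d'+r}\ \text{ with }d<d'\quad\Longrightarrow\quad r\le C\sqrt{d+1}.\tag{2}$$

A type is *favoured* if it is a prefix of $\omega$. The *excess* $\operatorname{ex}(v)$ is $|v|$ minus the length of the longest favoured prefix of $v$. For the favoured type $v$ of length $k$, put $B_k=\phi_v$ and $\tau_k=t_v$. Let $\mathcal L$ be the set of all subwords of the words $B_k(ab)$, where $k\ge0$ and $a,b\in A$.

## 3. A hierarchical decomposition of words

### 3.1 Tilings and lifts

A *tiling* of a positive word is a factorization $w=\prod_l\phi_{v^l}(a_l)$ into blocks, called *tiles*. It is *minimal* if the number of tiles is least possible. Put
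$$\Xi=\sum_l\operatorname{ex}(v^l)^2.$$
The *lift* $\gamma$ of the tiling is the free reduction of $\prod_l t_{v^l}a_lt_{v^l}^{-1}$. It has value $w$, and it determines the tiling.

Each vertex of $\gamma$ has the form $w[0,x]\,t_v$, with $x$ a tile boundary. We say that it lies *above* $x$ and has type $v$ and level $|v|$. Edges labelled $t_i$ go *up*, and edges labelled $t_i^{-1}$ go *down*. The following facts are immediate.

- If a vertex above $x$ is followed by a down edge, its type is a prefix of the type of the tile ending at $x$.
- If it is preceded by an up edge, its type is a prefix of the type of the tile starting at $x$.
- An up edge is never immediately followed by a down edge.

A $t$-edge of $\gamma$ is *unfavoured* if the type of its upper endpoint is not favoured. A *leg* is a subpath whose $t$-edges all go in the same direction and which has at most $2\lambda$ consecutive $A$-edges.

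**Lemma 3.1.** *Let $\gamma$ be the lift of a minimal tiling of $w$.*

1. *$\gamma$ is a concatenation of at most $4Q(w)$ legs, and it has at most $3\sqrt{Q(w)\Xi}$ unfavoured edges.*
2. *If $\gamma$ has a vertex of level $d$ above $x$, then $w[x-2\lambda^{d+1},x+2\lambda^{d+1}]$, if defined, is not a subword of any $\phi_v(u)$ with $u$ positive and $|v|\ge d+1$.*

*Proof.* 1. First let $w$ be a subword of a block. By Lemma 2.1, the blocks occurring in $w$ occupy $\lambda$-adic intervals, so the minimal tiling consists of the maximal ones. Their levels first increase and then decrease, with at most $2\lambda$ tiles of each level. All their types are prefixes of the type $v$ of a highest tile. So the lift consists of two legs and has $2\operatorname{ex}(v)$ unfavoured edges.

In general, a factorization realizing $Q(w)$ splits the tiles into at most $2Q(w)$ consecutive groups, each of which is a single tile or lies inside one factor. Each group is minimally tiled. Apply the first case to each group, and use Cauchy–Schwarz.

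2. Suppose otherwise. We may take $|v|=d+1$. Let $\mathcal B$ be the aligned block of level $d+1$ containing the letter just before $x$. Any block of level at most $d+1$ meeting $\mathcal B$ lies in the given window, so it is aligned.

If all tiles meeting $\mathcal B$ had level at most $d$, they would partition $\mathcal B$, contrary to minimality. So one of them has level at least $d+1$. Subdividing it into blocks of level $d+1$, we see that it contains $\mathcal B$ and that its type begins with $v$. The same holds just after $x$. Hence all vertices above $x$ have level at least $d+1$, a contradiction. ∎

A *skeleton* is a sequence $(w_0,\xi_1,w_1,\dots,\xi_V,w_V)$ of tiled positive words $w_i$, possibly empty, and rare letters $\xi_i$. Its lift is the path $Y=\gamma_0\xi_1\gamma_1\cdots\xi_V\gamma_V$, and its $\Xi$ is the sum over all its tiles. Types and levels on $\gamma_i$ are always relative to $w_i$.

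A *descent* is a subpath of some $\gamma_i$ which begins and ends with a $t$-edge and has exactly four $t$-edges, all going down. An *ascent* is defined likewise. In both cases the lower endpoint is the *foot* and the upper endpoint is the *top*.

A *ladder* consists of a descent and an ascent whose tops lie in the same left coset of $F$ and whose feet $o,o'$ satisfy
$$o^{-1}o'=f\in F,\qquad |f|\le\lambda^3.$$
It is a *valley* if the descent comes first along $Y$, and a *ridge* otherwise. A *joint* is a valley whose two tops have the same favoured type.

**Lemma 3.2.** *Consider a valley from $\gamma_i$ to $\gamma_j$ whose feet lie above $x$ and $x'$ and have the same type $v$. Put $d=|v|$ and $\Lambda=\lambda^{d+3}$. Then the tops have the same type $v^+$, and*
$$w_i[0,x]\;\phi_v(f)\;w_j[x',|w_j|]$$
*reduces to a positive word $\tilde w$. This word begins with $w_i[0,x-\Lambda]$ and ends with $w_j[x'+\Lambda,|w_j|]$. Moreover $\tilde w[x-50\Lambda,x+50\Lambda]$ is defined and is a subword of some $\phi_{v^+}(u)$ with $u$ positive. If the tilings are minimal, then $i\ne j$.*

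*Proof.* Applying $\pi$ shows that the tops have the same type. Suppose they lie above $x_0$ and $x_0'$ and differ by $f^+\in F$. A block $\phi_{v^+}(a)$ of $w_i$ ends at $x_0$, and a block $\phi_{v^+}(a')$ of $w_j$ starts at $x_0'$. So in $F$,
$$w_i[x_0-\lambda\Lambda,x]\;\phi_v(f)\;w_j[x',x_0'+\lambda\Lambda]=\phi_{v^+}(u),$$
where $u$ is the reduced form of $af^+a'$.

The left side has at most $\Lambda$ inverse letters. Each inverse letter of $u$ would contribute $\lambda\Lambda$ inverse letters to the reduced right side. Hence $u$ is positive. Since $|\phi_v(f)|\le\Lambda$, reduction cancels at most $\Lambda$ letters from each of the two outer words. This gives the assertions about $\tilde w$.

If $i=j$, then $\tilde w=w_i$, which contradicts Lemma 3.1(2) when the tiling is minimal. ∎

### 3.2 Paths without joints are short

**Lemma 3.3.** *Let $Y'$ be a subpath of the lift of a minimally tiled skeleton. Suppose that $Y'$ contains no joint, that it is a concatenation of at most $m$ legs and letters $\xi_i$, and that its endpoints are at distance at most $m$. If it has $U$ unfavoured edges, then $|Y'|\le C(m+U)$.*

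*Proof.* Close $Y'$ by a geodesic, and take a van Kampen diagram with at most $|Y'|+m$ faces. Its $t$-corridors, possibly of length zero, give a non-crossing pairing of the up edges of the boundary with the down edges. The upper endpoints of paired edges differ by an element of $F$. So do the lower endpoints, and that element has length at most $\lambda$ times the number of faces in the corridor.

We put each pair in the first of the following six classes that applies.

*Class 1: pairs involving some $\xi_i$ or the closing geodesic.* There are at most $2m$.

*Class 2: pairs whose corridor has more than $\lambda^2$ faces.* There are at most $(|Y'|+m)/\lambda^2$.

*Class 3: pairs among the three highest that join two given legs.* The graph recording which legs are joined is outerplanar, so it has at most $2m$ edges. There are thus at most $6m$ such pairs.

By planarity, the pairs joining two given legs occupy consecutive $t$-edges on both. So each remaining pair, together with the three pairs above it, defines a ladder.

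*Class 4: ladders with a top whose type is not favoured.* There are at most $U$.

*Class 5: the remaining valleys.* Consider one going from $\gamma_i$ to $\gamma_j$, with feet of levels $d$ and $d'$. If $i=j$, applying $\pi$ shows that the feet have the same type, which Lemma 3.2 excludes. So $i<j$. Also $d\ne d'$, because there is no joint.

Fix $i<j$, and let $\ell_i$ be the length of the part of $\gamma_i$ in $Y'$. Then $d<\ell_i$ and $d'<\ell_j$. Applying $\pi$ gives
$$\tau_d\tau_{d'}^{-1}=\pi(\xi_{i+1}\cdots\xi_j).$$
Thus $d-d'$ is constant. If $(d,d')$ and $(d+r,d'+r)$ both occur, then $\tau_d^{-1}\tau_{d+r}=\tau_{d'}^{-1}\tau_{d'+r}$. By (2), $d$ takes at most $C\sqrt{\min(\ell_i,\ell_j)}$ values.

Each value occurs only once. Otherwise there would be four feet $o_1,o_2,o_2',o_1'$, in this order and all of the same height. Between $o_1$ and $o_2$ the path $\gamma_i$ has an $A$-edge of level at least $d+4$, so $X(o_1^{-1}o_2)\ge\lambda^4$. Also $X(o_2'^{-1}o_1')\ge0$. Hence $X(o_1^{-1}o_1')\ge\lambda^4-\lambda^3>\lambda^3$, contrary to the definition of a ladder.

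The graph of pairs $\{i,j\}$ that occur is outerplanar. Its edges can therefore be assigned to endpoints so that each vertex receives at most two. So class 5 has size at most
$$C\sum_i\sqrt{\ell_i}\le C\sqrt{m|Y'|}.$$

*Class 6: the remaining ridges.* A ridge cannot lie in a single $\gamma_i$, since the displacement between its feet would have $X\ge\lambda^4$. So it goes from $\gamma_i$ to $\gamma_j$ with $i<j$. Let $E$ be its lowest up edge, and let $E'$ be the first later edge of $\gamma_i$ that returns to the level of the foot.

By planarity, the partner of $E'$ comes after $E$. It therefore does not lie in an earlier $\gamma_l$, so the pair containing $E'$ is not in class 6. The map $E\mapsto E'$ is injective. Hence class 6 is no larger than classes 1–5 together.

The number $n$ of $t$-edges is thus at most four times the total size of classes 1–5. Since $|Y'|\le(2\lambda+1)(n+m)$, we obtain
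$$|Y'|\le C\big(m+U+\sqrt{m|Y'|}\big)+\frac{4(2\lambda+1)}{\lambda^2}\,|Y'|.$$
The last coefficient is less than $1/10$, and the lemma follows. ∎

### 3.3 Runs and defects

Let $C_*$ be a constant, to be fixed below. A skeleton is *$m$-tight* if
$$|Y|\le C_*\big(m+\sqrt{m\Xi}\big).$$
Its tilings need not be minimal. The following notions are defined together, by induction on word length.

- A *run* is a possibly empty concatenation of *pieces*, each of which is a letter of $A$ or a defect. Its value is a positive word.
- A *decomposition* of a word $W$ is a factorization $W=P_0\xi_1P_1\cdots\xi_VP_V$ into runs and rare letters, together with tilings of the values $w_i=\overline{P_i}$. It has an associated skeleton.
- A *defect* is a word whose value is a nonempty word of $\mathcal L$ and which has a $V$-tight decomposition with $V\ge1$.

**Proposition 3.4.** *For a suitable $C_*$, independent of $\theta$, every word $W$ has a $(V+|\overline W|_\Gamma)$-tight decomposition.*

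*Proof.* For a positive word $w$, let $\delta_w(z)$ be the largest $r$ such that $w[z-r,z+r]$ is defined and lies in $\mathcal L$. This function is $1$-Lipschitz. Call a run with value $w$, with a given factorization into pieces, *regular* if the interval $I$ of positions occupied by each of its defects satisfies
$$|I|\le2\delta_w(z)+\operatorname{dist}(z,I)\qquad\text{for all positions }z.\tag{3}$$

Runs without defects are regular, so $W$ has a decomposition into regular runs. Choose one with $V$ least possible, and use minimal tilings. If its lift has no joint, then Lemmas 2.2(2), 3.1(1) and 3.3 show that it is $(V+|\overline W|_\Gamma)$-tight, provided $C_*$ is large.

Suppose there is a joint. Choose one for which the subpath $Y'$ between the feet is shortest, so that $Y'$ contains no joint. Use the notation of Lemma 3.2, and put $V'=j-i\ge1$. We will merge $P_i\xi_{i+1}\cdots\xi_jP_j$ into one regular run, contradicting the choice of $V$.

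*Step 1: cutting.* By Lemma 3.1(2), $\delta_{w_i}(x)<2\lambda^{d+1}$. So by (3), every piece of $P_i$ satisfies
$$|I|\le\Lambda+\operatorname{dist}(x,I).\tag{4}$$
Hence $P_i$ has a boundary between pieces at some $x_1\in[x-3\Lambda,x-\Lambda]$. Likewise $P_j$ has one at some $x_2\in[x'+\Lambda,x'+3\Lambda]$. Let $D$ be the subword of $W$ between these two boundaries.

By Lemma 3.2, $\overline D$ is a subword of $\tilde w$. It occupies an interval containing $x$, of length between $\Lambda$ and $7\Lambda$. Put $\tilde\delta=\delta_{\tilde w}$. A subword of $B_{d+4}(u)$ of length $100\Lambda$ lies in $\mathcal L$, so
$$\tilde\delta(z)\ge50\Lambda-|z-x|.\tag{5}$$
In particular $\overline D\in\mathcal L$.

*Step 2: $D$ is a defect.* The part of the skeleton between $x$ and $x'$ is minimally tiled and has value $\phi_v(f)$. Let $\Xi'$ be its sum of squared excesses. The path $Y'$ is obtained from its lift by adding $t_v^{-1}$ and $t_v$ at the two ends and cancelling, and $v$ is favoured. Lemmas 2.2(1), 3.1(1) and 3.3 therefore give
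$$|Y'|\le C\big(V'+\sqrt{V'\Xi'}\big).$$

The words $w_i[x_1,x]$ and $w_j[x',x_2]$ have length at most $3\lambda^{d+3}$, and each is a subword of the image under $B_d$ of a positive word. Tile them by maximal aligned blocks of level at most $d$. These tiles have excess zero, and the lifts have length at most $C(d+1)$. Since $|Y'|\ge2d+1$, the resulting decomposition of $D$ has a lift of length at most $C|Y'|$.

None of these constants depends on $C_*$. So $D$ is a defect if $C_*$ is large enough.

*Step 3: the merged run is regular.* It consists of the pieces of $P_i$ before $x_1$, then $D$, then the pieces of $P_j$ after $x_2$. Its value is $\tilde w$. For $D$, condition (3) follows from (5). Now take an old defect with $I\subset[0,x_1]$, and a position $z$.

- If $z\ge x$, then (4) and (5) give $|I|\le\Lambda-(z-x)+\operatorname{dist}(z,I)\le\tilde\delta(z)+\operatorname{dist}(z,I)$.
- If $z+\tilde\delta(z)<x_1$, then $\tilde\delta(z)=\delta_{w_i}(z)$, and (3) is unchanged.
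- Otherwise $0<x-z\le\tilde\delta(z)+3\Lambda$. Then (5) gives $\tilde\delta(z)\ge23\Lambda$, and (4) gives $|I|\le4\Lambda+\tilde\delta(z)+\operatorname{dist}(z,I)$. This implies (3).

Defects to the right of $D$ are handled in the same way, with left and right exchanged. ∎

## 4. Tuning the weights

Given $0<\varepsilon<1$, $M\ge1$ and $(\alpha_0,\beta_0)\in\mathbb R^2$, define a finitely supported positive measure $\nu$ on $\Gamma$ by
$$\log_2\nu(a)=\alpha_0+\chi(a)\beta_0-\tfrac4{99},\qquad \nu(ab)=\nu(a)\nu(b)\ \text{ for dimers }ab,$$
$$\nu(a^{-1})=\nu(t_+^{\pm1})=\varepsilon,\qquad\nu(t_-^{\pm1})=\varepsilon/M.$$
It is admissible. It has loops of two and of three steps, so it is aperiodic.

Let $\operatorname{wt}(W)$ be the product of $\nu$ over the letters of $W$, times a factor $2$ for each dimer in $W$. Dimers cannot overlap. So $\operatorname{wt}(W)$ is the total weight of the sequences of $\nu$-steps that spell $W$. Each such sequence has between $|W|/2$ and $|W|$ steps.

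The *size* of a word is
$$\|W\|=(1+|W|)\lambda^{\operatorname{osc}W},$$
where $\operatorname{osc}W$ is the difference between the largest and smallest heights along $W$. Size is submultiplicative, it strictly decreases on passing to a proper subword, and $|X(W)|<\|W\|$.

Let $Z_n(w)$ be the total weight of the runs with value $w$ that can be factored using only defects of size at most $n$. Each word is counted once. This is a finite sum, and it equals $1$ for the empty word.

By (S1), $Z_n(\phi_v(a))$ depends on $a$ only through its colour. So we can define the *coordinates* $(\alpha,\beta)$ of $(n,v)$ by
$$\log_2Z_n(\phi_v(a))=\alpha+\chi(a)\beta-\tfrac4{99}.$$
Let $(\alpha_k,\beta_k)$ be the coordinates of $(\lambda^k,\omega_1\cdots\omega_k)$. For $k=0$ this agrees with the notation above.

Fix $p\ge\lambda+2$. We will choose $\eta>0$ small, and then $\varepsilon$ small. Constants $C$ may now depend on $p$, but not on $\eta$, $\varepsilon$, $M$, $\theta$ or the scale. Consider the two conditions
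$$\sum_{D\text{ defect},\ \|D\|\le n}\|D\|^p\operatorname{wt}(D)\le\eta,\tag{$D_n$}$$
$$-0.03\le\alpha_j\le0\quad\text{and}\quad0.49\le\omega_{j+1}\beta_j\le1.01\qquad\text{for all }j\le k.\tag{$E_k$}$$
Condition $(E_k)$ implies $Z_{\lambda^j}(B_j(a))\ge1/4$ for $j\le k$.

**Lemma 4.1.** *Assume $(E_k)$ and $(D_n)$, with $n\le\lambda^{k+1}$ and $\eta$ small.*

1. *For nonempty $w,w'$, let $J=1$ if their junction is a dimer and $J=0$ otherwise. Then*
$$|\log_2Z_n(ww')-\log_2Z_n(w)-\log_2Z_n(w')-J|\le C\eta.$$
2. *The runs counted in $Z_n(w)$ that have a factorization with prescribed pieces $D_1,\dots,D_r$ at prescribed distinct positions have total weight at most*
$$Z_n(w)\prod_{l=1}^r\Big(C|\overline{D_l}|^{\lambda}\operatorname{wt}(D_l)\Big).$$
3. *For $n'\le n$, we have $Z_{n'}(w)\ge\big(1-C\eta|w|/n'^2\big)Z_n(w)$.*

*Proof.* All factorizations here use defects of size at most $n$. Call a run *$x$-bad* if some factorization of it has a defect $D$ starting within distance $\|D\|$ of the position $x$. We prove by induction on $|w|$ that, for every $x$, the $x$-bad runs with value $w$ have weight at most $\eta'Z_n(w)$. Here $\eta'=C_1\eta\le1/4$, and $C_1$ is determined below.

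A run with value $ww'$ that is not $|w|$-bad splits as $PP'$, where $P$ and $P'$ are runs with values $w$ and $w'$. The word $P$ ends with the last letter of $w$, and $P'$ begins with the first letter of $w'$. So its weight is $2^J\operatorname{wt}(P)\operatorname{wt}(P')$.

Conversely, suppose that $P$ is not $|w|$-bad and $P'$ is not $0$-bad. Then the same weight formula holds. Moreover $PP'$ determines $P$, as its shortest prefix with $X\ge|w|$. The claim therefore gives
$$(1-\eta')^2\le\frac{Z_n(ww')}{2^JZ_n(w)Z_n(w')}\le(1-\eta')^{-1}.\tag{6}$$
The left inequality uses the claim only for the shorter words $w$ and $w'$.

In the induction step for a word $w$, we may thus use $Z_n(u)Z_n(u')\le2Z_n(uu')$ whenever $|uu'|\le|w|$. Let $D$ be a defect of size at most $n$ whose value is a subword of $w$. Since $\overline D\in\mathcal L$, it is a product of at most $2\lambda(1+\log_\lambda|\overline D|)$ blocks $B_j(a)$. For these blocks $\lambda^j<n$, so $j\le k$ and $Z_n(B_j(a))\ge1/4$. Hence
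$$Z_n(\overline D)\ge8^{-2\lambda(1+\log_\lambda|\overline D|)}\ge C^{-1}|\overline D|^{-\lambda}.$$
This bound also holds when $D$ is a letter.

Write $w=u_0\overline{D_1}u_1\cdots\overline{D_r}u_r$. The weight in part 2 is at most $4^r\prod Z_n(u_l)\prod\operatorname{wt}(D_l)$, while $Z_n(w)\ge4^{-r}\prod Z_n(u_l)\prod Z_n(\overline{D_l})$. This proves part 2 for $w$, with a constant independent of $C_1$.

Now sum part 2, with $r=1$, over all defects $D$ and over the at most $3\|D\|$ positions near $x$. By $(D_n)$, the $x$-bad runs have weight at most $C\eta Z_n(w)$. This fixes $C_1$ and closes the induction.

Part 1 is (6). For part 3, sum part 2 over the defects of size greater than $n'$ and over all $|w|$ positions, using $p\ge\lambda+2$. ∎

The block $\phi_{vi}(a)$ is the product of the blocks $\phi_v(b)$ over the letters $b$ of $\phi_i(a)$, and $\phi_v(b)$ begins and ends with $b$. By (S3) and Lemma 4.1(1), the coordinates of $(n,vi)$ are therefore within $C\eta$ of the image of the coordinates of $(n,v)$ under
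$$T_i(\alpha,\beta)=(100\alpha+2i\beta,\ 4\beta-3i).\tag{7}$$

**Lemma 4.2.** *Assume $(E_k)$ and $(D_n)$, with $\lambda^k\le n\le\lambda^{k+1}$ and $\eta$ small. Suppose that $w$ has a tiling by blocks of level at most $k$, with lift $\gamma$. Then, summing over the runs counted in $Z_n(w)$,*
$$\sum_P\|P\|^p\operatorname{wt}(P)\le C^{|\gamma|+1}\,2^{-\Xi}.$$

*Proof.* By Lemma 4.1(3), the coordinates of $(n,\omega_1\cdots\omega_j)$ are within $C\eta$ of $(\alpha_j,\beta_j)$ for $j\le k$. By (7) and $(E_k)$, appending the wrong sign $-\omega_{j+1}$ produces coordinates with
$$\alpha\le-0.9,\qquad|\beta|\le7.2\le8|\alpha|.$$
If $\alpha\le-0.9$ and $|\beta|\le8|\alpha|$, then appending either sign produces $(\alpha',\beta')$ with
$$\alpha'\le80\alpha,\qquad|\beta'|\le36|\alpha|\le|\alpha'|/2.$$
It follows that $\log_2Z_n(\phi_v(a))\le9-\operatorname{ex}(v)^2$ for $|v|\le k$. Lemma 4.1(1) now gives $Z_n(w)\le C^{|\gamma|}2^{-\Xi}$.

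A run $P$ with value $w$ has at most $|w|$ pieces. So $\|P\|\le(1+|w|)\prod\|D\|$, where the product is over at most three distinct defects of $P$: a longest one, and those attaining the extreme heights. By Lemma 4.1(2) and $(D_n)$, the sum in question is at most $C(1+|w|)^CZ_n(w)$. Finally, $1+|w|\le C^{|\gamma|}$. ∎

We also need a count of skeletons. For every $C_1$ there is $C_2$ such that, for $m\ge1$,
$$\sum_{m\text{-tight skeletons}}C_1^{|Y|+1}\,2^{-\Xi/2}\le C_2^m.\tag{8}$$
Indeed, a skeleton is determined by the word $Y$ with the letters $\xi_i$ marked. So for some constant $K$ there are at most $K^l$ skeletons with $|Y|=l$. Tightness and the arithmetic–geometric mean inequality give $(2KC_1)^{|Y|}2^{-\Xi/2}\le C^m$, and (8) follows.

Call $(\alpha_0,\beta_0)$ *tuned* if $(E_k)$ holds for all $k$.

**Proposition 4.3.** *If $\varepsilon$ is small enough, then a tuned pair exists for every $\theta$ and $M$. For every tuned pair, $(D_n)$ holds for all $n$.*

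*Proof.* Assume $(E_k)$ and $(D_n)$, with $\lambda^k\le n<\lambda^{k+1}$. Take a tight decomposition $P_0\xi_1\cdots\xi_VP_V$ of a defect $D$ of size at most $n+1$. Each $P_i$ has size at most $n$. So it is counted in $Z_n(w_i)$, and the tiles of $w_i$ have level at most $k$. Also
$$\|D\|\le(2\lambda)^V\prod\|P_i\|,\qquad\operatorname{wt}(D)\le\varepsilon^V\prod\operatorname{wt}(P_i).$$
By Lemma 4.2 and (8), the sum in $(D_{n+1})$ is at most $\sum_{V\ge1}(C\varepsilon)^V$, which is at most $\eta$ for small $\varepsilon$.

Condition $(D_1)$ is vacuous. By induction, $(E_k)$ alone therefore implies $(D_{\lambda^{k+1}})$. This proves the second assertion. By (7) and Lemma 4.1(3), it also shows that, for $\eta$ small,
$$(E_k)\quad\Longrightarrow\quad\Delta_k:=(\alpha_{k+1},\beta_{k+1})-T_{\omega_{k+1}}(\alpha_k,\beta_k)\in[-0.01,0.01]^2.\tag{9}$$

Each $\Delta_k$ is a continuous function of $(\alpha_0,\beta_0)\in\mathbb R^2$. Let $(\Delta_k',\Delta_k'')$ be the nearest point to $\Delta_k$ in $[-0.01,0.01]^2$, and define
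$$\hat\beta_k=\sum_{j\ge1}4^{-j}\big(3\omega_{k+j}-\Delta''_{k+j-1}\big),\qquad\hat\alpha_k=-\sum_{j\ge1}100^{-j}\big(2\omega_{k+j}\hat\beta_{k+j-1}+\Delta'_{k+j-1}\big).$$
These numbers satisfy the inequalities in $(E_k)$ for all $k$, and
$$(\hat\alpha_{k+1},\hat\beta_{k+1})=T_{\omega_{k+1}}(\hat\alpha_k,\hat\beta_k)+(\Delta_k',\Delta_k'').$$

The continuous map $(\alpha_0,\beta_0)\mapsto(\hat\alpha_0,\hat\beta_0)$ sends $[-2,2]^2$ into itself. By Brouwer's theorem it has a fixed point. At this point $(\alpha_k,\beta_k)=(\hat\alpha_k,\hat\beta_k)$ for all $k$, by induction: equality up to $k$ gives $(E_k)$, and then (9) gives $\Delta_k=(\Delta_k',\Delta_k'')$. So the fixed point is tuned. ∎

For a tuned pair, Lemmas 4.1(2) and 4.2 hold with $n=\infty$ and with no restriction on levels, by monotone convergence.

## 5. Proof of Theorem A

We may assume $p\ge\lambda+2$. Take any $\theta$ and $M$, a small $\varepsilon$, and a tuned pair. Put
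$$G(g)=\sum_n\nu^{*n}(g)=\sum_{\overline W=g}\operatorname{wt}(W).$$
By Proposition 3.4, Lemma 4.2 and (8),
$$\sum_{W\ne\emptyset,\ \overline W=g}\|W\|^p\operatorname{wt}(W)\le\sum_V\varepsilon^VC^{V+|g|_\Gamma}.$$
Only values $V\ge|h(g)|$ occur, and only $V\ge1$ if $g=e$. Therefore
$$\sum_{n\ge1}n^p\nu^{*n}(e)\le C\varepsilon,\qquad G(g)\le C^{|g|_\Gamma+1}\varepsilon^{|h(g)|}.\tag{10}$$

For a lower bound, Lemma 4.1(3) gives
$$Z_{\lambda^j}(B_{2j}(a))\ge\tfrac12Z_{\lambda^{2j}}(B_{2j}(a))\ge\tfrac18.$$
Each run counted on the left has at least $\lambda^j$ pieces. Appending $\tau_{2j}a^{-1}\tau_{2j}^{-1}$ turns it into a loop. So, if $N(k)$ denotes the number of minus signs in $\omega_1\cdots\omega_k$,
$$\sum_{n\ge\lambda^j/2}\nu^{*n}(e)\ge\tfrac18\,\varepsilon^{4j+1}M^{-2N(2j)}.\tag{11}$$
These tails decay at most polynomially in $\lambda^j$. Hence $\sum\nu^{*n}(e)z^n$ has radius of convergence exactly $1$.

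Let $\mu=\nu/\nu(\Gamma)$. Then $R=\nu(\Gamma)$ and $G_R(x,y)=G(x^{-1}y)$. Part 1 follows from (10).

For part 2, let $b_k=B_k(a)=\tau_ka\tau_k^{-1}$. Suppose a word for $b_k$ has maximal height $H$ and has $l$ letters from $A^{\pm1}$. Then $l\lambda^H\ge X(b_k)=\lambda^k$, so its length is at least $2H+l\ge2k+1$. Thus $\tau_ka\tau_k^{-1}$ is geodesic. By $(E_k)$ and (10),
$$G(b_k)\ge\tfrac14,\qquad G(\tau_k)\,G(a\tau_k^{-1})\le(C\varepsilon)^{2k}.$$
Part 2 follows for small $\varepsilon$.

For part 3, suppose the two kernels $K_i(y)=G_R(t_i,y)/G_R(e,y)$ extend continuously to $\Gamma\cup\partial\Gamma$. They are bounded away from $0$ and $\infty$. By compactness, $\log K_i(y)-\log K_i(y')\to0$ as $|y|_\Gamma\to\infty$, uniformly over pairs with $y$ on a geodesic $[e,y']$.

Apply this with $i=\omega_{j+1}$, $y=\tau_j^{-1}\tau_k$ and $y'=\tau_j^{-1}b_k$, and sum over $0\le j<k$. The sums telescope, giving
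$$\log\frac{G_R(\tau_k,b_k)}{G_R(e,b_k)}=\log\frac{G_R(e,e)}{G_R(e,\tau_k)}+o(k).$$
This contradicts part 2. ∎

## 6. Failure of the strong ratio limit property

As in Kozma's graph [Ko], we combine two parts which dominate in turn at different time scales. Here the parts are free factors.

### 6.1 A criterion for free products

Let $\nu_1,\nu_2$ be finitely supported admissible aperiodic positive measures on groups $\Gamma_1,\Gamma_2$. Put $g_i(z)=\sum_n\nu_i^{*n}(e)z^n$, and assume
$$g_i'(1)\le\tfrac14.\tag{12}$$
On $\Gamma_1*\Gamma_2$ define
$$\kappa_i=\frac{g_i(1)}{g_1(1)+g_2(1)-1},\qquad\sigma=\kappa_1\nu_1+\kappa_2\nu_2,\qquad q_n=\frac{\kappa_2\,(\nu_2*\sigma^{*(n-1)})(e)}{\sigma^{*n}(e)}.$$
So $q_n$ is the probability that a loop of $n$ steps starts with a $\nu_2$-step.

If the normalization of $\sigma$ has SRLP, then $q_n$ converges. To see this, divide the numerator and denominator by $\sigma^{*(n-1)}(e)$. Both then converge. The limit of the denominator is positive, because $\sigma^{*n}(e)$ decays at most exponentially.

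Say that $\nu_1$ *dominates* $\nu_2$ if one of the following holds:

- (i) for some integer $s$, $g_1^{(s)}(1)=\infty$ and $g_2^{(s)}(1)<\infty$;
- (ii) $g_1$ has radius of convergence $1$, and $g_2$ has a larger radius.

**Lemma 6.1.** *If $\nu_1$ dominates $\nu_2$, then $\liminf q_n\le1/3$. If $\nu_2$ dominates $\nu_1$, then $\limsup q_n\ge2/3$.*

*Proof.* By symmetry it suffices to prove the first claim. We use the standard equations for free products [W1, §9]. Let $\mathcal G(z)=\sum\sigma^{*n}(e)z^n$. Let $U_i(z)$ be the generating function of first-return loops starting with a $\nu_i$-step. Put $u_i=1-1/g_i$ and $\zeta_i=\kappa_iz/(1-U_{3-i})$. Cutting a loop at its visits to $\Gamma_i$ gives
$$U_i=\kappa_iz\,\frac{u_i(\zeta_i)}{\zeta_i},\qquad\mathcal G=\frac{g_i(\zeta_i)}{1-U_{3-i}}=\frac{\zeta_i\,g_i(\zeta_i)}{\kappa_iz},\qquad U_i\,\mathcal G=g_i(\zeta_i)-1.\tag{13}$$

By monotone iteration, $(\zeta_1(1),\zeta_2(1))$ is the least nonnegative solution of
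$$y_{3-i}=\frac{\kappa_{3-i}}{1-\kappa_iu_i(y_i)/y_i},\qquad i=1,2.$$
The choice of $\kappa_i$ makes $(1,1)$ a solution. Each right side is increasing and convex on $[0,1]$, with derivative at $1$ at most $g_i'(1)/(g_1(1)g_2(1))<1$. So the solution in $[0,1]^2$ is unique, and $\zeta_i(1)=1$.

Write $\zeta=\zeta_2=\sum c_nz^n$ and $H=z\big(g_2(\zeta)-1\big)=\sum H_nz^n$. By (13), $H_{n+1}=q_n\sigma^{*n}(e)$. Also $\sigma^{*n}(e)\ge c_{n+1}$, since $\kappa_2\le1$. Suppose that $q_n\ge1/3$ for all large $n$. Then
$$H_n\ge c_n/3\qquad\text{for all large }n.\tag{14}$$

*Case (i).* Since $\zeta_1$ is a probability generating function without constant term, (13) gives $\mathcal G^{(s)}(1)\ge g_1^{(s)}(1)=\infty$. Using (13) with $i=2$, we get $\zeta^{(s)}(1)=\infty$. Let $k\le s$ be least with $\zeta^{(k)}(1)=\infty$. As $z\uparrow1$, the chain rule gives
$$H^{(k)}(z)\le g_2'(1)\,\zeta^{(k)}(z)+O(1).$$
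This contradicts (12) and (14).

*Case (ii).* Since $\zeta_1(z)\ge z$ for $z>1$, the series $\mathcal G$ has radius $1$. By (13), so does $\zeta$. We use a truncated exponential test function, in the manner of Foss and Korshunov [FK].

Fix a small $\varrho>0$. For each $b>0$ we can choose a real $T$ such that $\Phi(n)=\exp(b\min(n,T))$ satisfies $\sum c_n\Phi(n)=1+\varrho$. The function $\Phi$ is submultiplicative. Together with (14), this gives, as $b\to0$,
$$\frac\varrho3-O(b)\le\sum_nH_n\big(\Phi(n)-1\big)\le g_2(1+\varrho)-g_2(1)+O(b).$$
Let $b\to0$ and then $\varrho\to0$. We get $g_2'(1)\ge1/3$, contrary to (12). ∎

**Corollary 6.2.** *Let $\mathcal X$ be a nonempty compact metrizable space parametrizing groups with measures as above, such that each $q_n$, $n\ge2$, is continuous on $\mathcal X^2$. Suppose that $\mathcal X$ has dense subsets $\mathcal X^+,\mathcal X^-$ such that every member of $\mathcal X^+$ dominates every member of $\mathcal X^-$. Then SRLP fails for a residual set of pairs in $\mathcal X^2$.*

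*Proof.* By Lemma 6.1, the open sets $\bigcup_{n\ge l}\{q_n<0.4\}$ and $\bigcup_{n\ge l}\{q_n>0.6\}$ are dense for every $l$. On their intersection over all $l$, the sequence $q_n$ does not converge. ∎

In both applications below, the weights of loops of any given length vary continuously with the parameter. By (12), the series for $g_i(1)$ converges uniformly. So $\kappa_i$ and $q_n$ are continuous.

### 6.2 Proof of Theorem B

Return to the measures $\nu$ of Section 4, with $p=\lambda+2$ and $\varepsilon$ small. By (10), they satisfy (12). Choose an integer $s$ with $\lambda^s\varepsilon^4>1$, and put $M=\lambda^{2(\lambda+1)s}$. As before, constants written $C$ do not depend on $s$ or $M$.

**Proposition 6.3.** *For every tuned pair, $\sum n^s\nu^{*n}(e)$ is infinite if $\theta$ is eventually $+1$, and finite if $\theta$ is eventually $-1$.*

*Proof.* In the first case $N(k)=o(k)$, and (11) gives the result.

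In the second case $N(k)\ge k/2-C_\theta$. It suffices to show that the trivial words $W$ with $s$ marked letters have finite total weight.

Fix a tight decomposition of each $W$ and a factorization of each of its runs. Do the same recursively inside each defect. This gives a plane tree whose internal vertices are $W$ and the nested defects, and whose leaves are the letters of $W$. Keep the subtree spanned by the root and the marked leaves. At each of its internal vertices, record the skeleton and the positions of the retained children. Every recorded skeleton is $V$-tight with $V\ge1$.

For such a vertex, let $r$ be the number of retained children, let $V^-$ be the number of letters $\xi_i$ equal to $t_-^{\pm1}$, and let $\ell=\sum_i(1+|w_i|)$. Each child has at most $\ell$ possible positions. Apply Lemmas 4.1(2) and 4.2 from the leaves upwards. The marked words with a given subtree and given skeletons have weight at most
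$$\prod_{\text{internal vertices}}\varepsilon^VM^{-V^-}C^{|Y|+1}\,2^{-\Xi}\,\big(C\ell^{\lambda+1}\big)^r.\tag{15}$$
Since $\ell\le C^{|Y|+1}$, one factor $C\ell^{\lambda+1}$ per vertex can be absorbed into $C^{|Y|+1}$. There remain $\sum(r-1)=s-1$ such factors.

To bound them, let $V_*$, $V_*^-$ and $\Xi_*$ be the totals over the subtree. Consider a tile of type $v$ and level $d$ at any vertex. Substitute that vertex's skeleton into its parent's, and continue up to the root. This gives a trivial word that contains the tile. The word has at most $V_*$ rare letters, of which at most $V_*^-$ equal $t_-^{\pm1}$.

By Lemma 2.2(3), the tile shares a subword of length at least $\lambda^d/(7V_*)$ with a block whose type has at most $V_*^-$ minus signs. By Lemma 2.1, that type agrees with $v$ in at least its first $d-\log_\lambda(14V_*)-1$ signs. Since $\operatorname{ex}(v)\le\sqrt{\Xi_*}$, we obtain
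$$d\le2V_*^-+\sqrt{\Xi_*}+\log_\lambda V_*+C_\theta.$$

By tightness, each skeleton has at most $C(V_*+\Xi_*)$ tiles. So at every vertex
$$\ell\le C_\theta\,(V_*+\Xi_*)^2\,\lambda^{2V_*^-+\sqrt{\Xi_*}}.$$
By the choice of $M$, the product of the remaining $s-1$ factors is at most $C_{\theta,s}\,2^{V_*+\Xi_*/2}M^{V_*^-}$. Hence (15) is at most
$$C_{\theta,s}\prod_{\text{internal vertices}}(2\varepsilon)^VC^{|Y|+1}\,2^{-\Xi/2}.$$
By (8), summing over skeletons contributes at most $C\varepsilon$ per vertex. There are at most $4^{l+s}$ plane trees with $l$ internal vertices and $s$ leaves. The total is therefore finite when $4C\varepsilon<1$. ∎

Let $\mathcal K$ be the set of triples $(\theta,\alpha_0,\beta_0)$ for which $(\alpha_0,\beta_0)$ is tuned. The set of defects of size at most $n$ depends on only finitely many coordinates of $\theta$. So each $(E_k)$ is a closed condition, and $\mathcal K$ is compact. By Proposition 4.3, it projects onto the space $\{\pm1\}^{\mathbb N}$ of all $\theta$.

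By Zorn's lemma, there is a minimal compact set $\mathcal X\subset\mathcal K$ that still projects onto $\{\pm1\}^{\mathbb N}$. Let $\mathcal X^\pm$ be the set of points of $\mathcal X$ whose $\theta$ is eventually $\pm1$. The closure of $\mathcal X^\pm$ has a compact dense projection, so by minimality it equals $\mathcal X$.

By Proposition 6.3, every member of $\mathcal X^+$ dominates every member of $\mathcal X^-$. Corollary 6.2 gives the required measure on $\Gamma*\Gamma$. ∎

### 6.3 Proof of Theorem C

We work in the compact space of marked groups $F_3/\mathcal N$, where two groups are close if they satisfy the same short relations. The diagonal product
$$F_3/\mathcal N\otimes F_3/\mathcal N'=F_3/(\mathcal N\cap\mathcal N')$$
is a continuous operation. We use diagonal products of lamplighter groups, as in Brieussel and Zheng [BZ].

Let $H$ be a marked quotient of $H_\infty=\mathbb Z/2*\mathbb Z/3$. Let $L(H,k)$ be the wreath product $H\wr\mathbb Z$, marked by the shift, the first generator of $H$ at site $0$, and the second generator at site $k$. Put $L_0=L(\mathbb Z/2\times\mathbb Z/3,0)$.

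A word of length less than $k$ uses the two lamp generators of $L(H_\infty,k)$ on disjoint sets of sites. Hence $L(H_\infty,k)\to L_0$ as $k\to\infty$.

Let $\mathcal X^+$ be the set of amenable marked groups that have $L_0$ as a marked quotient, and let $\mathcal X$ be its closure. For $\Sigma\in\mathcal X^+$, the non-amenable groups $\Sigma\otimes L(H_\infty,k)$ converge to $\Sigma\otimes L_0=\Sigma$.

These groups lie in $\mathcal X$. Indeed, $H_\infty$ is residually finite, so it is a limit of finite quotients $H_j$. The groups $\Sigma\otimes L(H_j,k)$ lie in $\mathcal X^+$ and converge to $\Sigma\otimes L(H_\infty,k)$. So the set $\mathcal X^-$ of non-amenable members of $\mathcal X$ is dense.

On each group in $\mathcal X$, take the $l$-th convolution power of the image of the lazy simple random walk on $F_3$. Every group in $\mathcal X$ maps onto $L_0$, so its return probabilities are at most those of $L_0$. Since $L_0$ has exponential growth, its lazy walk returns at time $n$ with probability at most $C\exp(-cn^{1/3})$ [Va]. So for a large fixed $l$, (12) holds throughout $\mathcal X$.

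By Kesten's criterion [Ke], the Green series has radius $1$ exactly for the amenable groups. Thus every member of $\mathcal X^+$ dominates every member of $\mathcal X^-$.

The spectral radius $\sup_n\nu^{*2n}(e)^{1/2n}$ is lower semicontinuous and at most $1$, so $\mathcal X^+$ is a dense $G_\delta$ subset of $\mathcal X$. The residual set in Corollary 6.2 therefore contains a pair of amenable groups $(\Sigma_1,\Sigma_2)$. The normalization of the corresponding measure $\sigma$ is symmetric, finitely supported, admissible and aperiodic, and it does not have SRLP. ∎
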